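\documentclass[12pt]{amsart}

\usepackage[hmarginratio={1:1}]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathrm{D}}
\newcommand\Hm{\mathrm{H}}
\newcommand\dv{\mathrm{d}}
\newcommand\std{\mathrm{std}}
\newcommand\Leg{\mathcal{L}}
\newcommand\F{\mathcal{F}}
\newcommand\Pc{\mathcal{P}}
\newcommand\MS{\operatorname{SS}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\lk{\operatorname{lk}}
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\set[1]{\{#1\}}
\newcommand\defword[1]{\emph{#1}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{propn}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

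\title{Exotic tight contact structures from solenoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Fauteux-Chapleau and Helfer that
$\R^{2n-1}$ carries infinitely many tight contact structures when $n>2$.
The proof yields continuum many, all of them open subsets of the standard
contact $\R^{2n-1}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The purpose of this paper is to give a short proof of the main theorem of
Fauteux-Chapleau and Helfer \cite{FCH}, which is the first sentence of the
following statement.

\begin{thm}[see Theorem~\ref{thm:exotic}]\label{thm:intro}
  If $n>2$, then $\R^{2n-1}$ carries infinitely many tight contact structures,
  no two of which are contactomorphic, and none of which is contactomorphic to
  $\R^{2n-1}_\std$. Moreover, there are continuum many such structures, each
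  contactomorphic to an open subset of $\R^{2n-1}_\std$.
\end{thm}

The bound on $n$ is sharp, since $\R^3$ has only one tight contact structure
\cite{Eli92}. The second sentence of the theorem answers the second question in
\cite[Problem~2.8]{Eli18}, which asks for an open subset of standard contact
space that is diffeomorphic but not contactomorphic to it. We are not aware of
an earlier answer.

Let us recall what was known. The examples of \cite{FCH} are punctured Brieskorn
spheres and their connected sums. To tell them apart, that paper extends contact
homology to convex open manifolds, proves that the result is independent of the
convex structure, and counts Reeb orbits, in two cases according to the parity
of $n$. Uljarevi\'c \cite{Ulj} found a second way to distinguish punctured
Brieskorn spheres from $\R^{2n-1}_\std$: he constructs a variant of symplectic
homology and uses it to exhibit a ball that cannot be made small by a contact
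isotopy.

We use an invariant whose invariance needs no proof: the first homology group
$\Hm(V)$ of the space of Legendrian copies of $S^1\times S^{n-2}$ in $V$. This
group is countable. So only countably many sets of primes can occur as the set
of primes dividing an element of $\Hm(V)$, and it suffices to show that
uncountably many sets occur as $V$ varies. There is no need to compute $\Hm(V)$.

Our examples are explicit open subsets $V_C$ of the cosphere bundle $S^*\R^n$,
depending on a compact set $C\subset\R^3$. Carrying a small circle around a loop
in $\R^3\setminus C$ and taking conormal bundles gives a homomorphism
$\Hm_1(\R^3\setminus C)\to\Hm(V_C)$. When $C$ is a solenoid, its meridian is
divisible by a prescribed infinite set of primes. We show that the image of the
meridian is divisible by no other prime, by finding linking numbers in the
monodromy of a sheaf. The tools for this are the basic microsupport estimates of
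\cite{KS} and the theorem of Guillermou, Kashiwara and Schapira \cite{GKS} that
sheaves can be carried along contact isotopies. Holomorphic curves enter only
through the quoted fact that $\R^{2n-1}_\std$ is tight.

Several of the ideas have precedents. Monodromy was used to study loops of
Legendrians by K\'alm\'an \cite{Kal}, by Sabloff and Sullivan \cite{SS}, and,
with sheaves, by Casals and Gao \cite{CG}. Okamoto and Poppr \cite{OP} treat
loops of conormal tori in $S^*\R^3$ using the cord algebra. Encoding sets of
primes in nested solid tori is classical, as in McMillan's contractible
$3$-manifolds \cite{McM}, and showing that a family is countable-to-one is a
device familiar from exotic $\R^4$'s \cite{DF}. Proposition~\ref{propn:nonstd}
combines the non-squeezing criterion used in \cite{Ulj} with the
non-displaceability argument of \cite[\S4]{GKS}.

\subsection{Recollections on sheaves}
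Our reference is \cite{KS}; a summary is in \cite[\S1]{GKS}. We write $\D(M)$
for the locally bounded derived category of sheaves of $\Q$-vector spaces on a
manifold $M$, and call its objects sheaves. Each $F\in\D(M)$ has a microsupport
$\MS(F)\subset T^*M$, a closed conic set which is determined locally on $M$. Its
non-zero covectors define a subset $\MS^\infty(F)$ of the cosphere bundle
$S^*M=(T^*M\setminus0)/\R_{>0}$. For closed $\Lambda\subset S^*M$, the full
subcategory on the $F$ with $\MS^\infty(F)\subset\Lambda$ is denoted
$\D_\Lambda(M)$. For a properly embedded submanifold $N\subset M$, we write
$S^*_NM$ for its conormal sphere bundle and $\Q_N$ for the constant sheaf on
$N$, extended by zero.

We need the following facts \cite[Propositions~5.4.5, 5.4.4, 5.4.13, 5.4.14 and
Corollary~5.4.19, in this order]{KS}.
\begin{enumerate}[(S1)]
\item\label{S:const} $\MS^\infty(F)$ is empty if and only if the cohomology
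  sheaves of $F$ are locally constant. If $f$ is a submersion, then
  $\MS(f^{-1}F)$ consists of the pullbacks of the covectors in $\MS(F)$.
\item\label{S:push} Let $f$ be proper on the support of $F$. If a covector at
  $y$ lies in $\MS(Rf_*F)$, then its pullback at some point of $f^{-1}(y)$ lies
  in $\MS(F)$. The converse holds when $f$ is a closed embedding. In particular,
  $\MS^\infty(\Q_N)=S^*_NM$.
\item\label{S:restr} If $\MS^\infty(F)\cap S^*_NM=\emptyset$, then every
  covector in $\MS(F|_N)$ is the restriction of one in $\MS(F)$.
\item\label{S:tensor} If $\MS^\infty(F)$ is disjoint from the antipodal image
  $-\MS^\infty(G)$, then $\MS(F\otimes G)\subset\MS(F)+\MS(G)$.
\item\label{S:morse} If $F\in\D(\R^n)$ has compact support and $\MS(F)$ misses
  the graph of $\dv x_1$, then $\Hm^*(\R^n;F)=0$.
\end{enumerate}

\subsection{Preliminaries and notation}
Throughout, $n>2$ is fixed, and we regard $\R^3$ as the subspace
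$\R^3\times\set0$ of $\R^n$.

\subsubsection{Contact manifolds}
We identify $S^*\R^n$ with $\set{(x,\xi)\in\R^n\times S^{n-1}}$, with contact
form $\xi\cdot\dv x$. Tight means not overtwisted in the sense of \cite{BEM}. By
definition, open subsets of tight manifolds are tight. The manifold
$\R^{2n-1}_\std$ is tight \cite{BEM}, and is contactomorphic to the complement
of a point in the standard sphere \cite[Proposition~2.1.8]{Gei}.

\subsubsection{Spaces of Legendrians}\label{subsubsec:spaces}
For a contact $(2n-1)$-manifold $V$, let $\Leg(V)$ be the space of Legendrian
submanifolds diffeomorphic to $S^1\times S^{n-2}$, with the $C^\infty$ topology.
It is second countable, being a subspace of the quotient of the space of
embeddings by a group action. By the Legendrian neighbourhood theorem
\cite[\S2.5]{Gei}, each $\Lambda\in\Leg(V)$ has an open neighbourhood
parametrized by a convex open subset of $C^\infty(\Lambda)$, via $1$-jet graphs.
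By smoothing in these charts, we may compute $\pi_1$ using smooth loops and
homotopies which are stationary near the ends of each parameter interval.

If $N\subset\R^n$ is an embedded circle, then $S^*_N\R^n\in\Leg(S^*\R^n)$.

\subsubsection{Movies}
Let $T$ be an open interval or $\R^2$, and let $(\Lambda_u)_{u\in T}$ be a
smooth family of Legendrians in $S^*M$, locally parametrized by
$a\mapsto(x(a,u),[\xi(a,u)])$. Its \defword{movie} is the Legendrian
\[
  \Lambda=\set{(x,u,[\xi,\tau])\mid
  x=x(a,u),\ \xi=\xi(a,u),\ \tau=-\xi(\partial_ux)}\subset S^*(M\times T).
\]
Note that every point of $\Lambda$ has $\xi\ne0$ and $(x,[\xi])\in\Lambda_u$.
The movie of a family of conormal bundles $S^*_{N_u}M$ is the conormal bundle of
$\bigcup_uN_u\times\set u$.

\section{Preparations for the definition of monodromy}

\subsection{Lifting families of Legendrians}
A \defword{lift} of a family with movie $\Lambda$ is a sheaf
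$\F\in\D_\Lambda(M\times T)$. We write $\F_u$ for its restriction to
$M\times\set u$. By \ref{S:restr}, we have $\F_u\in\D_{\Lambda_u}(M)$, and when
$T=\R^2$, the restriction of a lift to a line is a lift of the restricted
family.

\begin{thm}[{\cite[Proposition~3.12]{GKS}}]\label{thm:gks}
  Let $(\Lambda_t)_{t\in I}$ be a smooth family of properly embedded Legendrians
  in $S^*M$, parametrized by an open interval and independent of $t$ outside a
  compact subset of $S^*M$. Then for each $t\in I$, the functor
  \[
    \D_\Lambda(M\times I)\to\D_{\Lambda_t}(M),\qquad\F\mapsto\F_t,
  \]
  is an equivalence.
\end{thm}

The cited proposition is stated for the images of a closed set under a contact
isotopy of $S^*M$, viewed as a homogeneous Hamiltonian isotopy of
$T^*M\setminus0$. Our family is of this form by Legendrian isotopy extension
\cite[\S2.6]{Gei}: evaluate a contact form on the velocity of $\Lambda_t$, and
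extend this function to a compactly supported contact Hamiltonian.

\begin{lem}\label{lem:local-system}
  Let $(\Lambda_u)_{u\in T}$ be a family in $\Leg(S^*\R^n)$, all of whose
  members lie over one closed ball $K\subset\R^n$. Let $\F$ be a lift such that
  some $\F_u$ has compact support. Then $\F$ is supported in $K\times T$.

  If $G\in\D(\R^n)$ is such that $-\MS^\infty(G)$ misses every $\Lambda_u$, then
  for each $j$ the spaces $\Hm^j(\R^n;\F_u\otimes G)$ form a local system on
  $T$.
\end{lem}
\begin{proof}
  On the connected set $(\R^n\setminus K)\times T$, the cohomology sheaves of
  $\F$ are locally constant by \ref{S:const} and vanish somewhere. Hence they
  vanish on the whole set.

  Denote the pullback of $G$ to $\R^n\times T$ by $G$ as well. By \ref{S:const},
  its microsupport consists of covectors $(\xi',0)$ with $\xi'\in\MS(G)$. If
  $(\xi,\tau)\in\MS(\F)$ is non-zero, then $[\xi]\in\Lambda_u$, so
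  $\xi+\xi'\ne0$ for all such $\xi'$ at the same point. Thus \ref{S:tensor}
  applies, and shows that $\MS(\F\otimes G)$ contains no covector $(0,\tau)$
  with $\tau\ne0$. By \ref{S:push} and \ref{S:const}, the direct image of
  $\F\otimes G$ on $T$ has locally constant cohomology sheaves. By proper base
  change, their stalks are the spaces in question.
\end{proof}

\subsection{Loops based at the conormal bundle of a circle}
Fix an embedded circle $N\subset\R^n$ and set $A=S^*_N\R^n$. By a
\defword{loop at $A$} we mean a smooth family $(\Lambda_t)_{t\in\R}$ which
equals $A$ for $t$ in a neighbourhood of $\R\setminus(0,1)$. A lift of a loop
may be defined over any open interval containing $[0,1]$.

\begin{lem}\label{lem:return}
  If $\F$ is a lift of a loop at $A$ and $\F_0\cong\Q_N$, then $\F_1\cong\Q_N$.
\end{lem}
\begin{proof}
  Put $F=\F_1$. By Theorem~\ref{thm:gks}, $\End(F)\cong\End(\Q_N)=\Q$. By
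  Lemma~\ref{lem:local-system} with $G$ constant, $F$ has compact support and
  $\Hm^*(\R^n;F)\cong\Hm^*(N;\Q)$.

  We have $\MS^\infty(F)\subset A$. As $n>2$, the set $\R^n\setminus N$ is
  connected, so $F$ vanishes on it by \ref{S:const}. Hence $F$ is the direct
  image of a bounded complex on $N$, whose cohomology sheaves are local systems
  by \ref{S:push} and \ref{S:const}. Between local systems on a circle,
  $\operatorname{Ext}^k$ vanishes for $k\ge2$, so this complex is the direct sum
  of its shifted cohomology sheaves. Since $\End(F)=\Q$, there is just one
  summand. Since $F$ has non-zero cohomology in both degrees $0$ and $1$, that
  summand is an unshifted local system $L$.

  Now $\Hm^0(N;L)$ and $\Hm^1(N;L)$ are the invariants and coinvariants of the
  monodromy of $L$. As both are non-zero, there are a surjection $L\to\Q_N$ and
  an injection $\Q_N\to L$. Their composite is a non-zero element of
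  $\End(L)=\Q$, hence invertible. Therefore $L\to\Q_N$ is an isomorphism.
\end{proof}

\section{Defining the invariant and the monodromy}

\subsection{The invariant}
\begin{defn}
  For a contact $(2n-1)$-manifold $V$, set $\Hm(V)=\Hm_1(\Leg(V);\Z)$. The
  \defword{type} of $a\in\Hm(V)$ is the set of primes $p$ with $a\in p\Hm(V)$.
  We write $\Pc(V)$ for the set of types of all elements of $\Hm(V)$.
\end{defn}

A contactomorphism $V\to V'$ induces a homeomorphism $\Leg(V)\to\Leg(V')$, so
$\Pc(V)=\Pc(V')$.

\begin{lem}\label{lem:countable}
  The group $\Hm(V)$, and hence the set $\Pc(V)$, is countable.
\end{lem}
\begin{proof}
  We argue as for the fundamental group of a manifold. By
  \S\ref{subsubsec:spaces}, $\Leg(V)$ is covered by countably many contractible
  open sets $U_i$, and each $U_i\cap U_j$ has countably many path components.
  Mark a point in each of these components. For each $i$ and each pair of marked
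  points in $U_i$, choose a path in $U_i$ joining them. After subdivision, every
  loop is seen to be freely homotopic to a finite concatenation of the chosen
  paths. So $\Hm(V)$ has countably many generators.
\end{proof}

\subsection{Monodromy around a knot}
For an oriented knot $c\subset\R^3$, let
\[
  Z_c=c\times\R^{n-3}\qquad\text{and}\qquad
  O_c=S^*\R^n\setminus S^*_{Z_c}\R^n.
\]

\begin{propn}\label{propn:monodromy}
  Let $(D_t)_{t\in\R/\Z}$ be a smooth loop of embeddings of the closed $2$-disc
  in $\R^3\setminus c$, and let $\beta$ be the loop traced by their centres. Let
  $a\in\Hm(O_c)$ be the class of the loop $t\mapsto S^*_{\partial D_t}\R^n$.
  Then there is a homomorphism $\mu\colon\Hm(O_c)\to\Q^\times$ with
  $\mu(a)=2^{\lk(\beta,c)}$.

  In particular, every prime dividing $a$ divides $\lk(\beta,c)$.
\end{propn}
\begin{proof}
  Let $L$ be the rank one local system on
  $\R^n\setminus Z_c=(\R^3\setminus c)\times\R^{n-3}$ whose monodromy along a
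  loop is $2$ raised to its linking number with $c$. Let $G$ be the extension of
  $L$ by zero to $\R^n$. In local coordinates in which $Z_c=\set0\times\R^{n-2}$,
  the sheaf $G$ is pulled back from $\R^2$. So \ref{S:const} gives
  $\pm\MS^\infty(G)\subset S^*_{Z_c}\R^n$.

  Set $N=\partial D_0$ and $A=S^*_N\R^n$, and for $F\in\D(\R^n)$ put
  \[
    E(F)=\Hom\bigl(\Hm^0(\R^n;F),\,\Hm^0(\R^n;F\otimes G)\bigr).
  \]
  Since $L$ is trivial on $D_0$, the space $E(\Q_N)$ is one-dimensional. The
  automorphisms of $\Q_N$ are scalars, and these act trivially on $E(\Q_N)$.
  Hence whenever $F\cong\Q_N$, the line $E(F)$ is \emph{canonically} identified
  with $E(\Q_N)$.

  \emph{Definition of $\mu$.}
  Let $\ell$ be a loop at $A$ in $\Leg(O_c)$. By Theorem~\ref{thm:gks}, it has a
  lift $\F$ with $\F_0\cong\Q_N$, unique up to isomorphism. By
  Lemma~\ref{lem:local-system}, applied to $G$ and to the constant sheaf, the
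  lines $E(\F_t)$ form a local system. By Lemma~\ref{lem:return},
  $\F_1\cong\Q_N$. So parallel transport from $0$ to $1$ is an automorphism of
  $E(\Q_N)$, that is, a number $\mu(\ell)\in\Q^\times$.

  The constant loop has a constant lift, so its $\mu$ is $1$. A lift of a
  concatenation of two loops restricts to lifts of each, and the second again
  starts at $\Q_N$ by Lemma~\ref{lem:return}. Thus $\mu$ is multiplicative.

  \emph{Homotopy invariance.}
  Let $(\Lambda_{t,s})_{(t,s)\in\R^2}$ be a smooth homotopy of loops at $A$ in
  $\Leg(O_c)$, from $\ell_0$ (for $s\le0$) to $\ell_1$ (for $s\ge1$). For each
  $s$, let $\Lambda^s\subset S^*(\R^n\times\R)$ be the movie of
  $t\mapsto\Lambda_{t,s}$. The $\Lambda^s$ agree outside a compact set, and by
  the formula for a movie, the movie of $s\mapsto\Lambda^s$ is the movie of the
  whole two-parameter family. So Theorem~\ref{thm:gks}, with $M=\R^n\times\R$,
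  extends the lift of $\ell_0$ to a lift $\F$ of the two-parameter family.

  The four sides of the square $[0,1]^2$ are $\ell_0$, $\ell_1$ and two constant
  loops. By Lemma~\ref{lem:return}, $\F_{t,s}\cong\Q_N$ at each corner. By
  Lemma~\ref{lem:local-system}, the lines $E(\F_{t,s})$ form a local system on
  $\R^2$, so parallel transport around the square is trivial. This says that
  $\mu(\ell_0)=\mu(\ell_1)$.

  We thus have a homomorphism $\pi_1(\Leg(O_c),A)\to\Q^\times$. It factors
  through the first homology of the component of $A$, and we extend it trivially
  over the other components.

  \emph{The value on $a$.}
  Reparametrize the given loop so that it is stationary near $t=0$. The constant
  sheaf on $\bigcup_t\partial D_t\times\set t$ is then a lift $\F$ of it. Here
  $\Hm^0(\R^n;\F_t)=\Q$ with trivial monodromy, while
  \[
    \Hm^0(\R^n;\F_t\otimes G)=\Hm^0(\partial D_t;L)\cong\Hm^0(D_t;L)
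    \cong L_{\beta(t)},
  \]
  compatibly with parallel transport. Therefore $\mu(a)=2^{\lk(\beta,c)}$.

  Finally, if $p$ divides $a$, then $2^{\lk(\beta,c)}$ is the $p$-th power of a
  rational number, so $p$ divides $\lk(\beta,c)$.
\end{proof}

\section{Exotic contact structures}

\subsection{The domains $V_C$}
Let $(r,\theta)$ be polar coordinates in the $(x_1,x_2)$-plane, and consider on
$\R^n$ the nowhere vanishing one-form
\[
  \eta=\dv x_3+x_1\dv x_2-x_2\dv x_1=\dv x_3+r^2\dv\theta.
\]
Put $e(x)=\eta_x/\abs{\eta_x}\in S^{n-1}$ and $\varepsilon=1/32$.

\begin{defn}
  For a compact set $C\subset\R^3$, let
  \[
    X_C=\set{(x,\xi)\in S^*\R^n\mid
    x\in C\times\R^{n-3},\ \abs{\xi+e(x)}\ge\varepsilon}.
  \]
  We define $V_C$ to be the open subset of $S^*\R^n$ obtained by removing $X_C$
  and the graph of $e$.
\end{defn}

Thus the fibre of $V_C$ over $x$ is a small spherical cap if
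$x\in C\times\R^{n-3}$, and a punctured sphere otherwise.

\begin{lem}\label{lem:ball}
  $V_C$ is diffeomorphic to $\R^{2n-1}$ and contactomorphic to an open subset of
  $\R^{2n-1}_\std$. In particular, it is tight.
\end{lem}
\begin{proof}
  Project each fibre stereographically from $e(x)$ onto $e(x)^\perp$, and choose
  an orthonormal frame of the bundle $e^\perp$ over $\R^n$. For a suitable
  constant $R>0$, this identifies $V_C$ with
  \[
    \set{(x,y)\in\R^n\times\R^{n-1}\mid
    x\notin C\times\R^{n-3}\text{ or }\abs y<R}.
  \]
  Choose a smooth function $\rho\ge0$ on $\R^n$ with zero set $C\times\R^{n-3}$,
  and a smooth non-increasing function $\chi\ge0$ on $\R$ with $\chi(s)>0$
  exactly when $s<R^2$. The set above is $\set{\rho(x)+\chi(\abs y^2)>0}$. The
  map
  \[
    (x,y)\mapsto\Bigl(x,\ \frac{y}{\rho(x)+\chi(\abs y^2)}\Bigr)
  \]
  is a diffeomorphism from it onto $\R^n\times\R^{n-1}$. Indeed, along each ray
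  in a fibre, the length of the second component has positive derivative and
  increases from $0$ to $\infty$.

  Next, put $x'=\frac12(x+(x\cdot\xi)\xi)$. Then $(x,\xi)\mapsto(x',\xi)$ is a
  diffeomorphism of $\R^n\times S^{n-1}$, and since $\xi\cdot\dv\xi=0$,
  \[
    \xi\cdot\dv x'-x'\cdot\dv\xi
    =\dv(x'\cdot\xi)-2x'\cdot\dv\xi
    =\dv(x\cdot\xi)-x\cdot\dv\xi=\xi\cdot\dv x.
  \]
  The form on the left is a positive multiple of the pullback of the standard
  contact form on $S^{2n-1}$ under radial projection of $(x',\xi)$. So
  $S^*\R^n$ is contactomorphic to the subset $\set{\xi\ne0}$ of the standard
  sphere, which omits a point.
\end{proof}

We now construct Legendrians in $V_C$. For $b\in\R^3\setminus C$, let $D_b$ be
the disc parametrized by
\[
  (u_1,u_2)\mapsto b+(u_1,\ u_2,\ b_2u_1-b_1u_2),
  \qquad u_1^2+u_2^2\le\sigma(b)^2,
\]
where $\sigma>0$ is a smooth function on $\R^3\setminus C$, small enough that
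every $D_b$ misses $C$. The form $\eta$ pulls back to $u_1\dv u_2-u_2\dv u_1$,
so it is non-zero on the tangent lines of $\partial D_b$. The conormal bundle
$A_b=S^*_{\partial D_b}\R^n$ therefore misses the graph of $e$. It also misses
$X_C$, and we obtain a continuous map
\[
  A\colon\R^3\setminus C\to\Leg(V_C),\qquad b\mapsto A_b.
\]

\begin{propn}\label{propn:nonstd}
  $V_C$ is not contactomorphic to $\R^{2n-1}_\std$.
\end{propn}
\begin{proof}
  In $\R^{2n-1}_\std$, the contact dilations about any point move a given compact
  set into any neighbourhood of that point. So if $V_C$ were standard, there
  would be a Legendrian isotopy in $V_C$ from some $A_b$ to a Legendrian
  disjoint from the graph of $\dv x_1$. Lift this isotopy, starting at
  $\Q_{\partial D_b}$. By Lemma~\ref{lem:local-system}, the final sheaf has
  compact support and non-zero cohomology, contradicting \ref{S:morse}.
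\end{proof}

\subsection{Solenoids}
Let $P=\set{p_1<p_2<\cdots}$ be an infinite set of primes, and put
$m_k=p_1\cdots p_k$, with $m_0=1$. With $w=(r-2)+ix_3$, the pair $(\theta,w)$
gives coordinates on the solid torus $\set{\abs w\le1}\subset\R^3$. Let $\gamma$
be its meridian $\set{\theta=0,\ \abs w=1}$.

\begin{lem}\label{lem:solenoid}
  There are knots $c_k$ with closed tubular neighbourhoods
  $T_0\supset T_1\supset\cdots$, all disjoint from $\gamma$, such that, for
  suitable orientations:
  \begin{enumerate}[(i)]
  \item\label{item:link} $\lk(\gamma,c_k)=m_k$;
  \item\label{item:conormal} $S^*_{Z_{c_k}}\R^n\subset X_{T_k}$.
  \end{enumerate}
\end{lem}
\begin{proof}
  We construct functions $w_k\colon\R\to\C$ of period $2\pi m_k$ and numbers
  $\delta_k>0$ such that, for every $\theta$, the $m_k$ points
  $w_k(\theta+2\pi j)$, $j\in\Z/m_k$, are more than $2\delta_k$ apart. Start
  with $w_0=0$ and $\delta_0=1/2$, and put
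  \[
    w_{k+1}(\theta)=w_k(\theta)+\tfrac12\delta_k\exp(i\theta/m_{k+1}).
  \]
  The points $w_{k+1}(\theta+2\pi j)$, $j\in\Z/m_{k+1}$, are distinct. For
  indices which differ modulo $m_k$, this follows from the choice of $\delta_k$.
  For indices which agree modulo $m_k$, the first summands agree and the second
  ones differ. By periodicity and compactness, we can choose a suitable
  $\delta_{k+1}\le\delta_k/2$.

  Let $c_k$ be the closed curve $\theta\mapsto(\theta,w_k(\theta))$, and let
  $T_k$ be the set of points $(\theta,w_k(\theta)+u)$ with $\abs u\le\delta_k$.
  These tubes are embedded and nested, and $T_0=\set{\abs w\le1/2}$. The knot
  $c_k$ crosses the disc $\set{\theta=0,\ \abs w\le1}$ exactly $m_k$ times,
  always in the same direction. This gives \ref{item:link}.

  For \ref{item:conormal}, note that $\abs{w_k'}\le\frac12\sum_j\delta_j\le1/2$
  and that $1\le r\le3$ on $c_k$. The tangent vector
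  $v=\partial_\theta+\operatorname{Re}(w_k')\partial_r
  +\operatorname{Im}(w_k')\partial_{x_3}$ of $c_k$ therefore satisfies
  \[
    \eta(v)=r^2+\operatorname{Im}(w_k')\ge1/2,\qquad\abs v<4,
  \]
  and also $\abs\eta<4$ along $Z_{c_k}$. If $\xi$ is a unit covector conormal to
  $Z_{c_k}$, then $\xi(v)=0$, and so
  \[
    \abs{\xi+e}\ge\frac{(\xi+e)(v)}{\abs v}
    =\frac{\eta(v)}{\abs\eta\,\abs v}\ge\frac1{32}=\varepsilon.\qedhere
  \]
\end{proof}

The intersection $C=\bigcap_kT_k$ is a solenoid. We write $V_P$ for the
corresponding domain $V_C$.

\subsection{Exotic $\R^{2n-1}$}
\begin{propn}\label{propn:type}
  The class $a=A_*[\gamma]\in\Hm(V_P)$ has type $P$.
\end{propn}
\begin{proof}
  Suppose that $p\in P$, so that $p$ divides some $m_k$. Linking with $c_k$ is
  an isomorphism $\Hm_1(\R^3\setminus T_k;\Z)\to\Z$, by Alexander duality. So
  $[\gamma]$ is divisible by $m_k$ in this group, hence in
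  $\Hm_1(\R^3\setminus C;\Z)$. Therefore $p$ divides $a$.

  Conversely, suppose that a prime $p$ divides $a$. Then
  \[
    A\circ\gamma=pz+\partial z'
  \]
  for a singular $1$-cycle $z$ and a singular $2$-chain $z'$ in $\Leg(V_P)$. The
  Legendrians occurring in this equation sweep out a compact subset of $V_P$.
  The closed sets $X_{T_k}$ decrease to $X_C$, which is disjoint from $V_P$, so
  for large $k$ this compact set misses $X_{T_k}$. By
  Lemma~\ref{lem:solenoid}~\ref{item:conormal}, it is then contained in
  $O_{c_k}$. Hence the class of $A\circ\gamma$ is divisible by $p$ in
  $\Hm(O_{c_k})$.

  Likewise, the discs $D_b$ with $b\in\gamma$ sweep out a compact subset of
  $\R^3\setminus C$, so they miss $T_k$ for large $k$.
  Proposition~\ref{propn:monodromy} now shows that $p$ divides
  $\lk(\gamma,c_k)=m_k$. Thus $p\in P$.
\end{proof}

\begin{thm}\label{thm:exotic}
  For every infinite set of primes $P$, the contact manifold $V_P$ is
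  diffeomorphic to $\R^{2n-1}$, is tight, and is contactomorphic to an open
  subset of $\R^{2n-1}_\std$, but not to $\R^{2n-1}_\std$ itself. The manifolds
  $V_P$ fall into continuum many contactomorphism classes.
\end{thm}
\begin{proof}
  The first sentence is Lemma~\ref{lem:ball} together with
  Proposition~\ref{propn:nonstd}. If $V_P$ is contactomorphic to a given contact
  manifold $V$, then $P\in\Pc(V_P)=\Pc(V)$ by Proposition~\ref{propn:type}. By
  Lemma~\ref{lem:countable}, each contactomorphism class therefore contains
  $V_P$ for only countably many $P$. As there are continuum many infinite sets
  of primes, there are continuum many classes.
\end{proof}

\begin{rmk}
  The argument does not decide whether two given domains $V_P$ and $V_{P'}$ are
  contactomorphic. Nor do we claim that they are convex, as the examples of
  \cite{FCH} are. In particular, we do not address the first question of
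  \cite[Problem~2.8]{Eli18}, which concerns balls with convex boundary.
\end{rmk}

\end{document}
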